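\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[The variation of maximal operators of convolution type]{Best constants for the variation of maximal operators of convolution type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inequality $\Var(M_\varphi f)\le C_\varphi\Var(f)$ for the maximal operator on $\R^d$ generated by a radially decreasing kernel $\varphi$. We prove that it holds, in every dimension, for the heat kernel and for all compactly supported Lipschitz kernels. Among the $\Lambda$-Lipschitz kernels supported in the unit ball, the largest value of $C_\varphi$ is shown to be of order $\log\Lambda$. We also construct, in every dimension, a kernel $\varphi$ and a function $f\in W^{1,1}(\R^d)$ for which $M_\varphi f$ has infinite variation. This disproves two conjectures of Carneiro and Weigt. Finally, we show that on the line the inequality with constant $1$ fails for kernels arbitrarily close to that of Hardy and Littlewood.
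\end{abstract}

\maketitle

\section{Introduction}

By a \emph{kernel} on $\R^d$ we will always mean a nonnegative, radial and radially nonincreasing function $\varphi$ with integral $1$. Writing $\varphi_r(x)=r^{-d}\varphi(x/r)$, its maximal operator is
$$
M_\varphi f(x)=\sup_{r>0}\,\varphi_r*|f|(x).
$$
For example, the normalized indicator of the unit ball gives the centered Hardy-Littlewood operator $M$, and the Gaussian $\gamma(x)=(2\pi)^{-d/2}e^{-|x|^2/2}$ gives the heat maximal operator. Every kernel is an average of normalized indicators of balls, and hence $M_\varphi f\le Mf$.

For $g\in L^1_{\rm loc}(\R^d)$, let $\Var(g)\in[0,\infty]$ be the total mass of its distributional gradient, and let $BV(\R^d)$ be the space of integrable functions of finite variation. The object of this paper is the smallest constant $C_\varphi\in(0,\infty]$ such that
\begin{equation}\label{main}
\Var(M_\varphi f)\le C_\varphi\Var(f),\qquad f\in BV(\R^d).
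\end{equation}
For $p>1$, Kinnunen's argument \cite{Kin} bounds $\|\nabla M_\varphi f\|_p$ by a multiple of $\|\nabla f\|_p$, uniformly in $\varphi$. The endpoint inequality \eqref{main} goes back to a question of Haj\l asz and Onninen \cite{HO} about $M$.

Our starting point is the work of Soria and Tradacete \cite{ST} on best constants for the Hardy-Littlewood operator $M_G$ of a finite graph $G$, which has led to a study of the analogue of \eqref{main} on graphs \cite{LX,GM,GKM}. On a graph the radii are integers. For the linear graph $L_n$, the maximal function of a Kronecker delta is of order $1/j$ at distance $j$, and
\begin{equation}\label{linear}
\|M_{L_n}\|_{\ell^1\to\ell^1}\approx\log n
\end{equation}
\cite[Proposition~3.3]{ST}. We will see that a suitable function can force $M_\varphi$ to use only radii close to $1,\dots,n$, and that the harmonic sum behind \eqref{linear} then reappears as a lower bound for $C_\varphi$ (Proposition~\ref{lower}).

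On the line, Kurka \cite{Kur} proved \eqref{main} for $M$. Carneiro and Svaiter \cite{CS} proved it, with constant $1$, for the heat and Poisson kernels. For indicator functions on $\R$, the constant $1$ was obtained by Bilz and Weigt \cite{BW} for $M$, and by Carneiro and Weigt \cite{CW} for every kernel.

In higher dimensions, the results for kernels other than the ball that we know of impose conditions on $f$. They cover radial functions for the heat and Poisson kernels \cite{CGR}, radial indicators and radially decreasing functions for all kernels \cite{CW}, and Hardy-Sobolev functions for smooth kernels \cite{PPSS}. For general $f$, endpoint bounds were proved by Weigt for the dyadic operator and for uncentered cubes \cite{W1,W2}, and the preprint \cite{OAI} treats centered disks in the plane.

Carneiro and Weigt conjectured that $C_\varphi\le1$ for every kernel on $\R$ \cite[Conjecture~1.1]{CW}, and that $C_\varphi\le C_d$ for every kernel on $\R^d$ \cite[Conjecture~1.3]{CW}. In both cases they asked, as an intermediate question, whether $C_\varphi$ is at least finite. We will prove the following, for every $d\ge1$:
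\begin{enumerate}[(i)]
\item $C_\varphi<\infty$ for the heat kernel and for every compactly supported Lipschitz kernel (Theorem~\ref{upper}).
\item The supremum of $C_\varphi$ over the $\Lambda$-Lipschitz kernels supported in the unit ball is of order $\log\Lambda$, as $\Lambda\to\infty$ (Theorem~\ref{optimal}).
\item There is a compactly supported kernel with $C_\varphi=\infty$ (Theorem~\ref{infinite}).
\end{enumerate}
Thus both conjectures are false and the intermediate question has a negative answer, while \eqref{main} does hold for regular kernels. The conjecture that $\Var(Mf)\le\Var(f)$ on $\R$ is not settled here. We do show that this inequality can be destroyed by an arbitrarily small change of the kernel (Theorem~\ref{nearbox}).

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, and $A\approx B$ if also $B\lesssim A$. The letters $c,C$ denote positive constants of this kind. Balls $B(x,r)$ are closed, and $\|\kappa\|$ is the mass of a measure $\kappa$.
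\medskip

Section~\ref{general} contains the tools for the upper bound. These are an inequality for the derivative of a maximum (Lemma~\ref{runs}) and the construction of vector fields which follow the direction of $\nabla f$ from scale to scale (Lemma~\ref{fields}). In Section~\ref{optest} we prove the three statements above. Section~\ref{close} deals with kernels on the line that are close to the Hardy-Littlewood kernel.

\section{General estimates}\label{general}

A maximum of functions which increase in some direction also increases in that direction, and so its derivative can be integrated without taking absolute values. Our first lemma applies this observation to strings of consecutive functions which are allowed to depend on the point. We will use repeatedly that two Sobolev functions have the same gradient almost everywhere on the set where they agree.

\begin{lemma}\label{runs}
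For $|k|\le K$, let $m_k\in W^{1,1}(\R^d)$ and let $s_k:\R^d\to[0,1]$ be Lipschitz. Set $s_{K+1}=0$ and $m=\max_km_k$, and let $k(x)$ be the first index with $m_{k(x)}(x)=m(x)$. If $\partial$ is a directional derivative, then
\begin{align*}
\int s_{k(x)}(x)\,(\partial m(x))_+\,dx\le{}&\sum_k\int s_k(\partial m_k)_-+\sum_k\int|s_k-s_{k+1}|\,|\partial m_k|\\
&+2\sum_{k<K}\int|m_k-m_{k+1}|\sum_{l\ge k}|\partial s_l|.
\end{align*}
\end{lemma}

\begin{proof}
Given $x$ and $\tau\in(0,1)$, call a \emph{run} any maximal interval of integers $[i,j]$ on which $s_k(x)>\tau$. For $k\le j$, set
$$
m_{k,j}=\max\{m_k,\dots,m_j\},\quad \sigma_{k,j}=\min\{s_k,\dots,s_j\},\quad w_{k,j}=\sigma_{k,j}-\sigma_{k,j+1}.
$$
Then $w_{k,j}(x)$ is the measure of the set of those $\tau$ for which $k$ lies in a run with upper endpoint $j$.

If $\tau<s_{k(x)}(x)$, the run $[i,j]$ containing $k(x)$ satisfies $m_{i,j}(x)=m(x)$. Also, $(\partial m_{i,j})_-\le\sum_{k=i}^j(\partial m_k)_-$ for every run. Hence, almost everywhere,
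$$
s_{k(x)}(\partial m)_+\le\int_0^1\sum_{\text{runs}}(\partial m_{i,j})_+\,d\tau\le\sum_ks_k(\partial m_k)_-+\int_0^1\sum_{\text{runs}}\partial m_{i,j}\,d\tau.
$$
Writing $m_{i,j}=m_j+\sum_{i\le k<j}(m_{k,j}-m_{k+1,j})$, the last term becomes
$$
\sum_jw_{j,j}\,\partial m_j+\sum_{k<j}w_{k,j}\,\partial(m_{k,j}-m_{k+1,j}).
$$
Here $w_{j,j}=(s_j-s_{j+1})_+$ and $0\le m_{k,j}-m_{k+1,j}\le|m_k-m_{k+1}|$. After integrating the second sum by parts, it only remains to check that
$$
\sum_{j\ge k}|\partial w_{k,j}|\le2\sum_{l\ge k}|\partial s_l|\quad\text{a.e.}
$$
Let $l(j)$ be the first index in $[k,j]$ at which $\sigma_{k,j}(x)$ is attained. Then $\partial w_{k,j}=\partial s_{l(j)}-\partial s_{l(j+1)}$ at almost every $x$. Since $l(j)$ is nondecreasing in $j$, each $\partial s_l$ occurs in at most two nonzero differences.
\end{proof}

For the rest of this section we fix $f\in C_c^\infty(\R^d)$, and we write $V=\|\nabla f\|_1$ and $u_r=\varphi_r*f$. We compare the $u_r$ with a sequence $f_k=\eta_k*f$, $k\in\Z$, in which each term is an average of the previous ones. There are two cases:
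\begin{enumerate}[(a)]
\item $\varphi=\gamma$. We take $\eta_k=\gamma_{2^k}$ and set $A_\varphi=1$.
\item $\varphi$ is a $\Lambda$-Lipschitz kernel supported in $B(0,1)$. We take as $\eta_k$ the law of $\sum_{i\le k}Y_i$, where the $Y_i$ are independent and uniformly distributed in $B(0,2^{i+2})$. Thus $\eta_k$ is supported in $B(0,2^{k+3})$. We set $A_\varphi=\log(2+\Lambda)$.
\end{enumerate}
In both cases, if $j<l$ then $\eta_l=T_{j,l}*\eta_j$, for an even probability density $T_{j,l}$ satisfying
\begin{equation}\label{Tlow}
T_{j,l}\gtrsim2^{-ld}\quad\text{on }B(0,2^{l+1}).
\end{equation}
In case (b), this holds because $|Y_{j+1}+\dots+Y_{l-1}|\le2^{l+1}$ whenever $|Y_{l-1}|,|Y_{l-2}|\le2^{l-1}$.

Let $v_k=\nabla f_k$ and $V_k=\|v_k\|_1$. The function $T_{j,l}*|v_j|-|v_l|$ is nonnegative and has integral $V_j-V_l$. In particular, $V_k$ is nonincreasing and
\begin{equation}\label{tele}
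\sum_{k\in\Z}(V_k-V_{k+i})\le iV,\qquad i\ge0.
\end{equation}

For $a\in B(0,1)$ and $\xi\in\R^d$, we measure how far $\xi$ is from pointing along $a$ by
$$
\Psi_a(\xi)=|\xi|-a\cdot\xi.
$$
This function of $\xi$ is nonnegative, convex and positively homogeneous. For every unit vector $\omega$,
\begin{equation}\label{angle}
|\omega-a|^2\le2\Psi_a(\omega),\quad\text{with equality if }|a|=1.
\end{equation}

\begin{definition}
A majorant of size $A$ consists of positive measures $\kappa_{i,k}$ supported in $B(0,2^{k+4})$ and functions $\ell_k\ge0$, for $i\ge0$ and $k\in\Z$, such that
$$
\sum_{i\ge0}(1+i)\sup_k\|\kappa_{i,k}\|\le A\qquad\text{and}\qquad\sum_k\|\ell_k\|_1\le AV.
$$
We associate with it the functions
$$
W_k^a=\sum_{i\ge0}\kappa_{i,k}*\Psi_a(v_{k-i})+\ell_k,\qquad W_k=W_k^0=\sum_{i\ge0}\kappa_{i,k}*|v_{k-i}|+\ell_k.
$$
\end{definition}

Adding two majorants adds their sizes. The next lemma contains everything that we need to know about the kernel.

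\begin{lemma}\label{majorants}\
\begin{enumerate}[(i)]
\item There is a majorant of size $C$ such that $|f_k-f_{k-1}|\le2^kW_k$, for every $k$.
\item There is a majorant of size $CA_\varphi$ such that, whenever $2^{k-3}\le r\le2^{k-1}$ and $|a|\le1$,
$$
|u_r-f_k|\le2^kW_k\qquad\text{and}\qquad\Psi_a(\nabla u_r)\le W_k^a.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with case (a). For $2^{k-3}\le r\le2^{k-1}$ we have $u_r=\gamma_t*f_{k-4}$ and $f_k=\gamma_b*f_{k-4}$, where $\gamma_b=T_{k-4,k}$ and $b/10\le t\le b\le2^k$. Thus $\gamma_t\le10^d\gamma_b$ and, by convexity,
$$
\Psi_a(\nabla u_r)\lesssim\gamma_b*\Psi_a(v_{k-4})=\Psi_a(v_k)+\big(T_{k-4,k}*|v_{k-4}|-|v_k|\big).
$$
By \eqref{tele}, the right-hand side comes from a majorant of size $4$, in which $\kappa_{0,k}$ is the Dirac mass at the origin. Moreover,
$$
\int_t^b\frac{|y|}\rho\gamma_\rho(y)\,d\rho\lesssim b^{-d}\int_0^b\Big(1+\frac{|y|^2}{\rho^2}\Big)e^{-|y|^2/2\rho^2}\,d\rho=b^{1-d}e^{-|y|^2/2b^2}\approx b\,\gamma_b(y).
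$$
Differentiating $\gamma_\rho*f_{k-4}$ in $\rho$, we get $|u_r-f_k|\lesssim2^k\gamma_b*|v_{k-4}|$. This proves (ii), and (i) is the particular case $r=2^{k-1}$.

We now consider case (b). Let $\mu_k$ be the law of $tY_k$, where $t$ is independent of $Y_k$ and uniform in $[0,1]$. The fundamental theorem of calculus gives
$$
|f_k-f_{k-1}|\le2^{k+2}\mu_k*|v_{k-1}|,
$$
which is (i). For $r$ as in (ii) we have $\varphi_r\le\Phi_k:=4^d\varphi_{2^{k-1}}$. Writing $u_r-f_k=\varphi_r*(f-f_k)+(\varphi_r*f_k-f_k)$, we obtain
$$
\frac{|u_r-f_k|(x)}{2^k}\le\sum_{i\ge0}2^{2-i}\,\Phi_k*\mu_{k-i}*|v_{k-i-1}|(x)+\int_0^1\!\!\int\Phi_k(y)|v_k(x-ty)|\,dy\,dt.
$$
The right-hand side comes from a majorant of size $C$.

For the last inequality we decompose $\varphi_r$ into \emph{nonnegative} averages of the $\eta_j$. By scaling, it suffices to do this for $k=0$. Let $J=\lceil\log_2(2+\Lambda)\rceil$, $\rho_i=2^{3-J-2i}$ and $g_0=\varphi_r$, and define
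$$
h_i(x)=\min_{B(x,\rho_i)}g_i,\qquad g_{i+1}=g_i-h_i*\eta_{-J-2i},\qquad i\ge0.
$$
Since $\eta_{-J-2i}$ is supported in $B(0,\rho_i)$, we have
$$
0\le g_{i+1}\le\min\{g_i,2\rho_i\Lip(g_i)\}\quad\text{and}\quad\Lip(g_{i+1})\le2\Lip(g_i).
$$
As $\Lip(g_0)\lesssim\Lambda$, it follows that $0\le h_0\le\Phi_0$ and $0\le h_i\le g_i\lesssim2^{-i}\chi_{B(0,1)}$, for $i\ge1$. Therefore $\varphi_r=\sum_ih_i*\eta_{-J-2i}$ and
$$
\Psi_a(\nabla u_r)\le\Phi_0*\Psi_a(v_{-J})+C\sum_{i\ge1}2^{-i}\chi_{B(0,1)}*\Psi_a(v_{-J-2i}).
$$
This gives a majorant of size $CJ$.
\end{proof}

To apply Lemma~\ref{runs} we need to know in which direction $v_k$ points. A change of direction by an angle $\theta$ makes $V_k$ drop only by a proportion $\theta^2$, whereas Lemma~\ref{runs} involves first powers of derivatives. We therefore use fields which ignore changes of direction smaller than
$$
\delta=\frac1{5\sqrt d}.
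$$
The idea is akin to the $\varepsilon$-approximation of bounded harmonic functions of Varopoulos and Garnett (see \cite[Chapter~VIII]{Gar}), with a smooth recursion in place of stopping times.

\begin{lemma}\label{fields}
Given $K\in\mathbb N$, there are Lipschitz maps $e_k,N_k:\R^d\to B(0,1)$ and functions $q_k\ge0$, for $|k|\le K$, with the following properties. Setting $e_{K+1}=0$,
\begin{equation}\label{follow}
|e_k-N_k|\le\delta+q_k\qquad\text{and}\qquad|e_k-e_{k+1}|\le q_k^2.
\end{equation}
Moreover, for every majorant of size $A$,
\begin{equation}\label{aligned}
\sum_{|k|\le K}\int W_k^{N_k(x)}(x)\,dx\lesssim AV
\end{equation}
and
\begin{equation}\label{packing}
\sum_{|k|\le K}\int W_k\Big(q_k^2+2^k\sum_{l=k}^K|\nabla e_l|\Big)\lesssim AV.
\end{equation}
\end{lemma}

\begin{proof}
Let $p\ge4$ be an integer, to be fixed at the end in terms of $d$. Until then, the implicit constants do not depend on $p$. Set $R_k=2^{k+p}$, and let $\omega_k=v_k/|v_k|$ (a fixed unit vector where $v_k=0$). Take a smooth probability density $\zeta$ supported in $B(0,1)$, and define, for $k=K,K-1,\dots,-K$,
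$$
N_k=\zeta_{R_k}*\omega_{k+p},\qquad q_k=\big(|N_k-e_{k+1}|-\delta\big)_+,\qquad e_k=e_{k+1}+\frac{q_k^2}{16}(N_k-e_{k+1}).
$$
Each $e_k$ is a convex combination of $e_{k+1}$ and $N_k$. Hence $|e_k|\le1$, $q_k\le2$, and \eqref{follow} holds. Write $B_k(x)=B(x,2^{k+4})\subset B(x,R_k)$, and set
$$
\theta_k(x)=R_k\sup_{B_k(x)}|\nabla N_k|,\qquad D_k(x)=\sup_{B_k(x)}|\nabla e_k|,\qquad\underline q_k(x)=\inf_{B_k(x)}q_k,
$$
$$
G_k=\sum_{l=k}^K\Big(\frac34\Big)^{l-k}\big(\underline q_l^2+\theta_l^2\big),\qquad X=\sum_{|k|\le K}\int q_k^2|v_k|.
$$
Note that $\theta_k\lesssim1$, $G_k\lesssim1$ and $X<\infty$. We divide the argument into four claims.
\medskip

\textit{Claim 1: For $j\le k$ there is a function $\Theta_{j,k}$ such that}
$$
\theta_k(x)^2+\sup_{z\in B_k(x)}\Psi_{N_k(z)}(\omega_j(x))\lesssim\Theta_{j,k}(x)\quad\textit{and}\quad\int\Theta_{j,k}|v_j|\lesssim V_j-V_{k+p}.
$$

Take
$$
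\Theta_{j,k}(x)=R_k^{-d}\int_{B(x,2R_k)}|\omega_{k+p}(y)-\omega_j(x)|^2\,dy.
$$
For $z\in B_k(x)$ we have
\begin{align*}
\Psi_{N_k(z)}(\omega_j(x))&=\frac12\int\zeta_{R_k}(z-y)|\omega_{k+p}(y)-\omega_j(x)|^2\,dy,\\
\nabla N_k(z)&=\int\big(\omega_{k+p}(y)-\omega_j(x)\big)\otimes\nabla\zeta_{R_k}(z-y)\,dy.
\end{align*}
Together with the Cauchy-Schwarz inequality, these give the first estimate. For the second, \eqref{Tlow} and \eqref{angle} yield
$$
\int\Theta_{j,k}|v_j|\lesssim\iint T_{j,k+p}(y-x)\big(|v_j(x)|-\omega_{k+p}(y)\cdot v_j(x)\big)\,dx\,dy=V_j-V_{k+p}.
$$

\textit{Claim 2: If $p$ is large enough, then}
$$
2^k\sum_{l=k}^KD_l(x)\lesssim2^{-p}G_k(x)\qquad\textit{and}\qquad\sup_{B_k(x)}q_k^2\lesssim G_k(x).
$$

We have $e_k=N_k+\Pi(e_{k+1}-N_k)$, where $\Pi(z)=(1-q^2/16)z$ and $q=(|z|-\delta)_+$. The map $\Pi$ is $C^1$. For $|z|\le2$, its differential is symmetric, with eigenvalues $1-q^2/16-q|z|/8$ (radial) and $1-q^2/16$ (tangential). Thus $\|D\Pi\|\le1$ and $\|I-D\Pi\|\le q$, so that
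$$
|\nabla e_k|\le|\nabla e_{k+1}|+q_k|\nabla N_k|.
$$
On the other hand, since $B_k(x)\subset B_{k+1}(x)$,
\begin{equation}\label{supq}
\sup_{B_k(x)}q_k\le\underline q_k(x)+2^{k+5}D_{k+1}(x)+2\theta_k(x).
\end{equation}
Combining both inequalities, we get
$$
D_k\le(1+2^{5-p}\theta_k)D_{k+1}+3R_k^{-1}\big(\underline q_k^2+\theta_k^2\big).
$$
If $p$ is large, then $1+2^{5-p}\theta_k\le3/2$, and iterating gives $2^kD_k\le3\cdot2^{-p}G_k$. Since $G_l\le(4/3)^{l-k}G_k$ for $l\ge k$, the first estimate follows. The second is then a consequence of \eqref{supq} and $G_k\lesssim1$.
\medskip

\textit{Claim 3: For every majorant of size $A$,}
$$
\sum_{|k|\le K}\int W_k\Big(q_k^2+2^{k+p}\sum_{l=k}^K|\nabla e_l|\Big)\lesssim A(X+pV).
$$

If $j<l$, then $\underline q_l^2\lesssim T_{j,l}*q_l^2$, by \eqref{Tlow}. Hence
$$
\int\underline q_l^2|v_j|\lesssim\int q_l^2\,\big(T_{j,l}*|v_j|\big)\le\int q_l^2|v_l|+4(V_j-V_l),
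$$
and the resulting bound is trivially true for $j=l$. By Claim~1, $\int\theta_l^2|v_j|\lesssim V_j-V_{l+p}$. Summing with the help of \eqref{tele}, we find that, for $i\ge0$,
$$
\sum_{|k|\le K}\int G_k|v_{k-i}|\lesssim\sum_{b\ge0}\Big(\frac34\Big)^b\big(X+(i+b+p)V\big)\lesssim X+(i+p)V.
$$
Now, for any $g\ge0$,
\begin{equation}\label{move}
\int g\,\big(\kappa_{i,k}*|v_{k-i}|\big)\le\|\kappa_{i,k}\|\int|v_{k-i}(x)|\sup_{B_k(x)}g\,dx.
\end{equation}
We apply this to the expression in parentheses in the claim, whose supremum on $B_k(x)$ is at most $CG_k(x)$ by Claim~2, and sum in $k$ and $i$. The functions $\ell_k$ contribute at most $CAV$, because $G_k\lesssim1$.
\medskip

\textit{Claim 4: If $p$ is large enough, then $X\lesssim pV$.}
\medskip

Using \eqref{angle} twice,
\begin{align*}
(N_k-e_{k+1})\cdot\omega_k&=\Psi_{e_{k+1}}(\omega_k)-\Psi_{N_k}(\omega_k)\ge\tfrac12|\omega_k-e_{k+1}|^2-\Psi_{N_k}(\omega_k)\\
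&\ge\tfrac14|N_k-e_{k+1}|^2-2\Psi_{N_k}(\omega_k).
\end{align*}
Since $|N_k-e_{k+1}|>\delta$ wherever $q_k>0$, Claim~1 gives
$$
\frac{\delta^2}{64}\,q_k^2|v_k|\le(e_k-e_{k+1})\cdot v_k+C\,\Theta_{k,k}|v_k|.
$$
Summing by parts in $k$, and then integrating by parts, we have
$$
\sum_{|k|\le K}\int(e_k-e_{k+1})\cdot v_k=\int e_{-K}\cdot v_{-K}-\sum_{-K<k\le K}\int(f_k-f_{k-1})\operatorname{div}e_k.
$$
The first term on the right is at most $V$. The sum is estimated by Lemma~\ref{majorants}~(i) and Claim~3. Altogether,
$$
X\lesssim pV+2^{-p}(X+pV),
$$
and the claim follows.
\medskip

We now fix $p$. Claims~3 and~4 give \eqref{packing}. Arguing as in \eqref{move} and using Claim~1, the left-hand side of \eqref{aligned} is at most
$$
C\sum_{i\ge0}\sum_k\|\kappa_{i,k}\|(V_{k-i}-V_{k+p})+\sum_k\|\ell_k\|_1\lesssim AV,
$$
by \eqref{tele}.
\end{proof}

\section{Optimal estimates for $C_\varphi$}\label{optest}

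We can now prove the endpoint inequality for regular kernels.

\begin{theorem}\label{upper}
Let $d\ge1$ and $f\in BV(\R^d)$.
\begin{enumerate}[(i)]
\item The heat maximal operator satisfies $\Var(M_\gamma f)\lesssim\Var(f)$.
\item If $\varphi$ is a $\Lambda$-Lipschitz kernel supported in $B(0,1)$, then
$$
\Var(M_\varphi f)\lesssim\log(2+\Lambda)\Var(f).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Assume first that $f\in C_c^\infty(\R^d)$, and keep the notation of Section~\ref{general}. For $|k|\le K$, let
$$
m_k(x)=\max\{u_r(x):2^{k-3}\le r\le2^{k-2}\},\qquad m=\max_{|k|\le K}m_k.
$$
These functions are Lipschitz and belong to $W^{1,1}(\R^d)$. Wherever $m_k$ is differentiable, $\nabla m_k(x)=\nabla u_r(x)$ for any maximizing $r$. Thus, with the majorant of Lemma~\ref{majorants}~(ii), we have almost everywhere
\begin{equation}\label{mk}
|m_k-m_{k+1}|\le2^{k+1}W_k,\quad|\nabla m_k|\le W_k,\quad\Psi_{N_k(x)}(\nabla m_k(x))\le W_k^{N_k(x)}(x).
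\end{equation}

Let $E_k$ be the set where $\nabla m_k\ne0$ and the unit vector $\omega=\nabla m_k/|\nabla m_k|$ satisfies $|\omega-e_k|>2\delta$. On $E_k$ we have $|\omega-N_k|+q_k>\delta$, by \eqref{follow}, and hence $\Psi_{N_k}(\omega)+q_k^2\gtrsim1$. It follows from \eqref{mk}, \eqref{aligned} and \eqref{packing} that
\begin{equation}\label{badset}
\sum_k\int_{E_k}|\nabla m_k|\lesssim A_\varphi V.
\end{equation}

For each of the $2d$ unit vectors $\nu$ parallel to a coordinate axis, set
$$
s_k^\nu=(\nu\cdot e_k-2\delta)_+.
$$
Consider a point outside $E_k$ at which $\nabla m_k\ne0$. If $s_k^\nu>0$, then $\nu\cdot\omega>0$. Also, some $\nu$ satisfies $\nu\cdot\omega\ge d^{-1/2}=5\delta$, and for this $\nu$ we have $s_k^\nu\ge\delta$. Therefore, outside $E_k$,
\begin{equation}\label{goodset}
s_k^\nu(\partial_\nu m_k)_-=0\ \text{ for all }\nu,\qquad\text{and}\qquad|\nabla m_k|\lesssim\sum_\nu s_k^\nu(\partial_\nu m_k)_+.
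\end{equation}

We apply Lemma~\ref{runs} to $s_k^\nu$ and $\partial_\nu$. The first sum on its right-hand side is controlled by \eqref{badset} and \eqref{goodset}. The other two are controlled by \eqref{mk} and \eqref{packing}, since $|s_k^\nu-s_{k+1}^\nu|\le q_k^2$ and $|\nabla s_l^\nu|\le|\nabla e_l|$. As $\nabla m=\nabla m_{k(x)}$ almost everywhere, we conclude that
\begin{equation}\label{trunc}
\int|\nabla m|\lesssim\sum_k\int_{E_k}|\nabla m_k|+\sum_\nu\int s^\nu_{k(x)}(x)(\partial_\nu m(x))_+\,dx\lesssim A_\varphi V,
\end{equation}
uniformly in $K$.

For a general $f\in BV(\R^d)$, choose $f^{(i)}\in C_c^\infty(\R^d)$ converging to $|f|$ in $L^1$, with $\|\nabla f^{(i)}\|_1\to\Var(|f|)\le\Var(f)$. For fixed $K$, the corresponding functions $m$ converge uniformly. By the lower semicontinuity of the variation and \eqref{trunc}, the supremum of $\varphi_r*|f|$ over $2^{-K-3}\le r\le2^{K-2}$ has variation at most $CA_\varphi\Var(f)$. These suprema increase to $M_\varphi f$, which is locally integrable because $f\in L^{d/(d-1)}$ (or $L^\infty$, if $d=1$). A second use of lower semicontinuity finishes the proof.
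\end{proof}

\begin{remark}
Since $M_\varphi$ does not change when $\varphi$ is dilated, Theorem~\ref{upper} applies to every compactly supported Lipschitz kernel. The proof does not cover the indicator of the ball. Neither does it cover the Poisson kernel, whose first moment is infinite.
\end{remark}

We turn to the lower bounds. The kernel will be the sum of a wide part and a very narrow part. Acting on a function $F$, the wide part will select the radii $1,\dots,n$. The narrow part will then act, with these radii only, on a large number of tiny oscillations placed near the origin. Let $\beta$ denote the kernel proportional to $(1-|x|^2)_+$.

\begin{lemma}\label{steer}
Let $n\ge2$ and $\psi=\frac12\beta+\psi_0$, where $\psi_0\ge0$ is radial, Lipschitz and supported in $B(0,1/2)$. There exist $\lambda\ge1$ and a compactly supported Lipschitz function $F\ge0$, equal to $\lambda$ on $B(0,1/2)$, with the following property. If $\varphi\ge\psi$ is a kernel and $\varphi-\psi$ is supported in $B(0,1/(4n+8))$, then $g(r)=\varphi_r*F(0)-\lambda$ satisfies
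$$
g\le1,\qquad g(1)=\dots=g(n)=1,\qquad g(r)\le0\ \text{ if }\dist(r,\{1,\dots,n\})\ge1/8.
$$
If $\psi_0=0$, then $\Lip(F)+\Var(F)\le n^C$.
\end{lemma}

\begin{proof}
Fix a smooth function $0\le\phi\le1$ supported in $(-1/8,1/8)$, with $\phi(0)=1$, and let $g_0(r)=\sum_{j=1}^n\phi(r-j)$. On smooth radial functions vanishing near the origin, which we identify with their profiles, consider the operators
$$
Ph(r)=\tfrac12\beta_r*h(0),\qquad Qh(r)=(\psi_0)_r*h(0).
$$
Since $r^{d+2}Ph(r)$ is a constant multiple of $\int_0^r(r^2-t^2)h(t)t^{d-1}\,dt$, the operator $P$ is invertible, and
$$
P^{-1}g(r)=Cr^{1-d}\big(r^{-1}(r^{d+2}g(r))'\big)'.
$$
If $h$ vanishes on $(0,t]$, then $Qh$ vanishes on $(0,2t]$. Hence the series
$$
h=\sum_{i\ge0}(-P^{-1}Q)^iP^{-1}g_0
$$
is locally finite. Its sum vanishes on $B(0,1/2)$ and satisfies $\psi_r*h(0)=g_0(r)$, for all $r>0$.

Let $H$ be the maximum of $|h|$ on $B(0,2n+4)$, let $c_0=\frac12\int_{|x|>1/2}\beta$, and set
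$$
\lambda=1+H/c_0,\qquad F(x)=(\lambda+h(x))\min\{1,(n+2-|x|)_+\}.
$$
Then $F-\lambda\le h$ on $B(0,2n+4)$, with equality on $B(0,n+1)$. For $r\le2n+4$, the function $(\varphi-\psi)_r$ is supported where $F=\lambda$. Thus $g(r)\le g_0(r)$ in this range, with equality if $r\le n+1$. For $r>2n+4$, we use that $F-\lambda\le H$ everywhere and $F=0$ outside $B(0,r/2)$, to get $g(r)\le H-c_0\lambda\le0$.

Finally, if $\psi_0=0$ then $h=P^{-1}g_0$, so that $|h|+|\nabla h|\lesssim n^2$, and the last assertion follows.
\end{proof}

For $n\ge2$, fix a kernel $\vartheta^n$ which is supported in $B(0,1)$, is constant on $B(0,1-1/(8n+8))$, and satisfies $\Lip(\vartheta^n)\lesssim n$.

\begin{proposition}\label{lower}
Let $n$ and $\psi$ be as in Lemma~\ref{steer}, and let $0<\alpha\le1/2$. There is an $s_0=s_0(n,\psi,\alpha)>0$ such that
$$
C_\varphi\gtrsim\alpha\log n
$$
for every kernel of the form $\varphi=\psi+\alpha\vartheta^n_s+\psi_1$, where $0<s\le s_0$ and $\psi_1\ge0$ is supported in $B(0,s/(8n+8))$. This bound is attained on nonnegative Lipschitz functions with compact support. If $\psi=\beta/2$ and $\alpha=1/2$, one can take $s_0=n^{-C}$.
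\end{proposition}

\begin{proof}
Fix a smooth function $b\ge0$, $b\not\equiv0$, supported in $B(0,1/8)$, with $b\le1$ and $|\partial_1b|\le1/4$. We first describe the functions $\partial_1(\vartheta^n_r*b)$. If $r\le n+1$, this function vanishes unless $r-1/4\le|y|\le r+1/8$. In particular,
\begin{equation}\label{zero}
\partial_1(\vartheta^n_r*b)(y)=0,\quad\text{if }|y|\in\tfrac12+\Z\text{ and }\dist(r,\{1,\dots,n\})<1/8.
\end{equation}
For $2\le j\le n$ and $y'\in\R^{d-1}$, with $|y'|\le j/2$, consider the segment
$$
S_{j,y'}=\{y=(t,y'):t<0,\ j-1/2\le|y|\le j+1/2\}.
$$
Its length is at most $C$, and along it $\vartheta^n_j*b$ goes from $0$ to $\vartheta_j^n(0)\int b\gtrsim j^{-d}$. Hence, for some constant $0<c_1\le1$,
\begin{equation}\label{peak}
\max_{S_{j,y'}}\partial_1(\vartheta^n_j*b)\ge c_1j^{-d}.
\end{equation}

Let $F$ and $\lambda$ be given by Lemma~\ref{steer}, and set
$$
\varepsilon=\frac{c_1\alpha}{8n^d},\qquad\rho=\frac{\varepsilon}{2(1+\Lip(F))},\qquad Z=B(0,\rho)\cap4(n+1)s\,\Z^d,
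$$
$$
G(x)=\sum_{z\in Z}(\partial_1b)\Big(\frac{x-z}s\Big),\qquad f=F+G.
$$
We have $\Var(G)\approx s^{d-1}\#Z\gtrsim\rho^d/(n^ds)$. We choose $s_0$ so that every $s\le s_0$ satisfies
$$
(4n+8)s\le\rho,\qquad2s\|\nabla\psi\|_1\le\varepsilon,\qquad\Var(F)\le\Var(G).
$$
In the particular case of the statement, $s_0=n^{-C}$ is enough. Since $|G|\le1/4$ and $G$ is supported where $F=\lambda$, we have $f\ge0$. Moreover, $\Var(f)\lesssim s^{d-1}\#Z$.

Take $x=z+sy$, with $z\in Z$ and $1\le|y|\le n+1$. Then $|x|\le2\rho$, and so, for every $r>0$,
$$
\big|\varphi_r*f(x)-\lambda-g(r)-\varphi_r*G(x)\big|\le|x|\Lip(F)\le\varepsilon.
$$
If $\dist(r,\{1,\dots,n\})\ge1/8$, this shows that $\varphi_r*f(x)\le\lambda+1$. For the remaining radii we examine the three parts of $\varphi$:
\begin{itemize}
\item $G$ is the derivative in $x_1$ of a function bounded by $s$, so that $|\psi_r*G(x)|\le s\|\nabla\psi\|_1/r\le\varepsilon$;
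\item the ball $B(x,sr)$ can only meet the term of $G$ centered at $z$, so that $\vartheta^n_{sr}*G(x)=\partial_1(\vartheta^n_r*b)(y)$;
\item $G$ vanishes on $B(x,s/8)$, so that $(\psi_1)_r*G(x)=0$.
\end{itemize}
For these radii we thus have
$$
\big|\varphi_r*f(x)-\lambda-g(r)-\alpha\,\partial_1(\vartheta^n_r*b)(y)\big|\le2\varepsilon.
$$

By \eqref{zero}, $M_\varphi f\le\lambda+1+2\varepsilon$ at the endpoints of $z+sS_{j,y'}$. Taking $r=j$ and using \eqref{peak}, $M_\varphi f\ge\lambda+1+c_1\alpha j^{-d}-2\varepsilon$ at some point of this segment. Hence the Lipschitz function $M_\varphi f$ has variation at least $c_1\alpha j^{-d}/2$ along it. The segments do not overlap, and integrating in $y'$ we get
$$
\Var(M_\varphi f)\gtrsim\alpha\,s^{d-1}\#Z\sum_{j=2}^nj^{d-1}j^{-d}\gtrsim\alpha\log n\,\Var(f).
$$
\end{proof}

\begin{remark}
For $d=1$, the proof produces next to each point of $Z$ a row of peaks, the $j$th of height of order $\alpha/j$. These heights are comparable to the values of $\alpha M_{L_n}\delta_1$, and the maximal function returns to its base level between consecutive peaks. In this way the variation records the $\ell^1$ norm in \eqref{linear}.
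\end{remark}

The logarithm in Theorem~\ref{upper} is therefore the correct order of growth:

\begin{theorem}\label{optimal}
Let $d\ge1$. For all sufficiently large $\Lambda$,
$$
\sup\big\{C_\varphi:\varphi\text{ is a $\Lambda$-Lipschitz kernel supported in }B(0,1)\big\}\approx\log\Lambda.
$$
\end{theorem}

\begin{proof}
The upper estimate is Theorem~\ref{upper}. Conversely, by Proposition~\ref{lower}, the kernel $\varphi=\frac12\beta+\frac12\vartheta^n_s$, with $s=n^{-C}$, has $C_\varphi\gtrsim\log n$. Its Lipschitz constant is at most $n^{C'}$, and it suffices to take $n=\lfloor\Lambda^{1/C'}\rfloor$.
\end{proof}

Repeating the construction at infinitely many scales, we obtain a single kernel for which \eqref{main} fails.

\begin{theorem}\label{infinite}
For every $d\ge1$ there exist a compactly supported kernel $\varphi$, locally Lipschitz on $\R^d\setminus\{0\}$, and a function $f\in W^{1,1}(\R^d)$, such that $\Var(M_\varphi f)=\infty$.
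\end{theorem}

\begin{proof}
Choose integers $n_j\ge2$ with $2^{-j}\log n_j\to\infty$, and let
$$
\varphi=\frac12\beta+\sum_{j\ge1}2^{-j-1}\vartheta^{n_j}_{s_j}.
$$
The $s_j$ are defined inductively. If $\psi^{(j)}$ denotes the sum of $\beta/2$ and the terms of index less than $j$, we require that $s_j\le s_0(n_j,\psi^{(j)},2^{-j-1})$, that $s_1\le1/2$, and that $s_j\le s_{j-1}/(8n_{j-1}+8)$ for $j\ge2$. Proposition~\ref{lower} then applies for every $j$, and gives $C_\varphi=\infty$.

Dilations do not change the quotient $\Var(M_\varphi f)/\Var(f)$, and they can make $\|f\|_1/\Var(f)$ arbitrarily small. Hence there are compactly supported Lipschitz functions $g_j\ge0$ and open balls $U_j$ such that
$$
\|g_j\|_{W^{1,1}}\le2^{-j}\qquad\text{and}\qquad\int_{U_j}|\nabla M_\varphi g_j|>j.
$$
By lower semicontinuity, there is an $\varepsilon_j>0$ such that every function which differs from $M_\varphi g_j$ by at most $\varepsilon_j$ on $U_j$ has variation greater than $j$. Each $M_\varphi g_i$ tends to $0$ at infinity. We can thus choose points $z_j$, one after another, so that
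$$
M_\varphi g_i(x-z_i)\le2^{-i}\varepsilon_j,\qquad x\in z_j+U_j,\ i\ne j.
$$
The function $f=\sum_jg_j(\cdot-z_j)$ belongs to $W^{1,1}(\R^d)$, and $0\le M_\varphi f-M_\varphi g_j(\cdot-z_j)\le\varepsilon_j$ on $z_j+U_j$. Therefore $\Var(M_\varphi f)>j$, for every $j$.
\end{proof}

\section{Kernels close to the Hardy-Littlewood kernel}\label{close}

The kernels of the previous section concentrate part of their mass very near the origin. One could still hope that $C_\varphi\le1$ on the line for kernels which resemble $\frac12\chi_{[-1,1]}$. Testing on two approximate Dirac deltas, we will see that this is not so.

\begin{theorem}\label{nearbox}
Let $s_0=0$ and $1/2<s_1<s_2<s_3=1$. Let $\varphi$ be the kernel on $\R$, supported in $[-1,1]$, given by
$$
\varphi(t)=a/s_j,\qquad s_{j-1}<|t|\le s_j,\quad j=1,2,3,
$$
and $\varphi(0)=a/s_1$, where $a$ is the normalizing constant. Then $C_\varphi>1$. Moreover, every $L^1$-neighborhood of $\frac12\chi_{[-1,1]}$ contains smooth, compactly supported kernels with $C_\varphi>1$.
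\end{theorem}

\begin{proof}
For $j=1,2,3$, define
$$
\frac1{x_j}=1+\frac1{s_j},\qquad\frac1{y_j}=1+\frac1{s_j}+\varepsilon,
$$
where $\varepsilon>0$ is so small that $y_1<x_1<y_2<x_2<y_3<x_3=1/2$. Since $s_1+s_2+s_3>2$, we can fix $y_4\in(1/2,1)$ with $1/(1-y_4)<s_1+s_2+s_3$. For small $w>0$, let
$$
f=\frac1w\big(\chi_{[-1,1]}+\chi_{[0,w]}+\varepsilon\chi_{[1-w,1]}\big),\qquad h=M_\varphi f-\frac1w.
$$
Then $\Var(f)=2(2+\varepsilon)/w$. The function $M_\varphi f$ tends to $0$ at infinity. Away from the jumps of $f$, it is continuous and not smaller than $f$. Evaluating it at
$$
w/2<y_1<x_1<y_2<x_2<y_3<x_3<y_4<1-w/2,
$$
we get
\begin{equation}\label{excess}
\Var(M_\varphi f)\ge\Var(f)+2\Big(\sum_{j=1}^3h(x_j)-\sum_{j=1}^4h(y_j)\Big).
\end{equation}

At $x_j$ we take the radius $r=1-x_j=1/(1+s_j)$, for which $x_j/r=s_j$. This gives
$$
h(x_j)\ge a\Big(\frac1{s_j}+\varepsilon\Big)(1+s_j)=\frac a{y_j}+a\varepsilon s_j.
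$$

Now fix $y\in(0,1)$ and let $w\to0$. The two narrow terms of $f$ contribute to $\varphi_r*f(y)$ an amount which is bounded uniformly in $r$ and $w$, and which vanishes for small $r$. The first term contributes at most $1/w$. It falls short of $1/w$ by an amount tending to infinity if $r$ exceeds $1-y$ by a fixed quantity. Since $\varphi$ is upper semicontinuous, it follows that
$$
\limsup_{w\to0}h(y)\le\sup_{0<r\le1-y}\frac1r\Big(\varphi\Big(\frac yr\Big)+\varepsilon\,\varphi\Big(\frac{1-y}r\Big)\Big).
$$
For $y=y_4$, this supremum equals $a\varepsilon/(1-y_4)$. For $y=y_j$, $j\le3$, the radii $r<1-y_j$ give at most $a/y_j$, because $t\varphi(t)\le a$. As $s_{j-1}<y_j/(1-y_j)<s_j$, the radius $r=1-y_j$ gives $a(1/s_j+\varepsilon)/(1-y_j)=a/y_j$. Hence the lower limit of the expression in parentheses in \eqref{excess} is at least
$$
a\varepsilon\Big(s_1+s_2+s_3-\frac1{1-y_4}\Big)>0,
$$
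and $C_\varphi>1$.

Finally, $|M_\varphi f-M_{\widetilde\varphi}f|\le\|\varphi-\widetilde\varphi\|_1\|f\|_\infty$. By lower semicontinuity, $C_{\widetilde\varphi}>1$ for every kernel $\widetilde\varphi$ close enough to $\varphi$ in $L^1$. Since $\varphi\to\frac12\chi_{[-1,1]}$ in $L^1$ as $s_1\to1$, the last assertion follows.
\end{proof}

\begin{remark}
Theorem~\ref{nearbox} does not give a counterexample for $M$ itself, since the excess of $\Var(M_\varphi f)/\Var(f)$ over $1$ that we obtain tends to $0$ as $s_1\to1$. It does show that a proof of $\Var(Mf)\le\Var(f)$ has to use more than the symmetry and monotonicity of the kernel, although these properties are enough for indicator functions \cite[Theorem~1.2]{CW}.
\end{remark}

\end{document}
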